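# Polynomial-time matching of dense graphs with arbitrary edge means at any constant correlation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe two weighted graphs on $n$ vertices whose edges are correlated through an unknown permutation. Exact recovery in polynomial time at an arbitrarily small constant correlation has been known only for specific models, such as the Correlated Gaussian Wigner model. We show that dense graphs need no such model. Suppose that the matched pairs of edge weights are bounded and independent, that the two weights in a pair have the same mean, and that their covariances are nonnegative and sum to at least $\rho n$ at every vertex. The means may be arbitrary and are unknown. Then one algorithm, which is told only $\rho$, recovers the permutation with high probability in time $n^{\mathrm{poly}(1/\rho)}$. Given $\mathrm{poly}(1/\rho)$ suitable seeds, it runs in time $O(n^4\log\log n)$. In particular, after a small random perturbation, *every* graph can be matched in polynomial time from two copies corrupted at any constant noise rate below $1/2$. The algorithm builds an initial point for the projected power method by a lifted version of the same iteration.

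## 1 Introduction

*Graph matching* asks for the bijection between the vertices of two graphs under which their edges agree best. It is used to de-anonymize networks, to align protein interaction networks and to compare shapes. The problem is NP-hard, so most guarantees concern random instances in which the two graphs are noisy versions of each other.

Araya, Braun and Tyagi [1] proved that, in the Correlated Gaussian Wigner (CGW) model, the *projected power method* (PPM) turns a good initial matching into the exact one at any constant noise level. They asked for an efficient initialization when the noise is large. Ding and Li [2, 3] then gave polynomial-time algorithms at every constant correlation, for the CGW model and for Erdős–Rényi graphs of polynomial average degree.

These algorithms rely on the edges being identically distributed. They track the joint law of the statistics they compute, and unknown structure in the graph destroys this control. Ding and Li [2, Section 1.3] therefore asked whether one can efficiently match two graphs subsampled from a general mother graph, under minimal assumptions on that graph. For arbitrary unknown edge probabilities, the best polynomial-time result we know of requires the correlation to tend to one [4]. We answer the question for dense graphs with independent edges.

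**Contributions.**

- We show that a bounded number of seeds suffices for exact recovery at every constant correlation, whatever the edge means are (Theorem 1). The running time is $O(n^4\log\log n)$, and the last step is one iteration of PPM.
- We deduce a polynomial-time algorithm that uses no seeds (Theorem 2). It receives no information about the model except a lower bound on the covariance at each vertex.
- We obtain a smoothed analysis of noisy graph isomorphism (Corollary 1). The same corollary covers dense block models with any number of communities, and the CGW model shifted by an arbitrary bounded matrix.

### 1.1 Notation

We write $\mathcal S_n$ for the permutations of $[n]$ and $\mathcal P_n$ for the permutation matrices, with $X_{ik}=1$ when $x(i)=k$. For a matrix $M$, we denote by $M_j$ its $j$-th row, by $M[I,J]$ a submatrix and by $M^{\circ2}$ its entrywise square. The norms $\|M\|$, $\|M\|_F$ and $\|M\|_1$ are the operator norm, the Frobenius norm and the sum of the absolute entries. A matrix whose rows are indexed by a subset of $[n]$ is padded with zero rows when convenient.

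The letter $C$ denotes absolute constants. The parameter $\rho\in(0,1)$ is fixed and $n$ is large in terms of $\rho$. All $o(1)$ terms depend only on $n$ and $\rho$. Running times count arithmetic operations and samples of real random variables.

### 1.2 Mathematical description

For symmetric matrices $A,B$ with zero diagonal, graph matching is the problem

$$\max_{x\in\mathcal S_n}\ \sum_{i<j}A_{ij}B_{x(i)x(j)}.\tag{P}$$

We use two projections onto $\mathcal P_n$. The first, $\tilde\tau(M)$, solves the linear assignment problem $\max_{X\in\mathcal P_n}\langle X,M\rangle$. The second, $\tau(M)$, is the greedy rule of [5]: select the largest entry, delete its row and column, and repeat. One iteration of PPM maps $X$ to $\tau(AXB)$.

### 1.3 Statistical models for correlated random graphs

**Correlated inhomogeneous model $\mathcal M(n,\rho,x^*)$.** The matrices $A,B$ are symmetric, with zero diagonal and entries in $[0,1]$. The pairs $(A_{ij},B_{x^*(i)x^*(j)})$, $i<j$, are independent. Their laws may all be different, subject to two conditions.

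- **(M1)** $\mathbb EA_{ij}=\mathbb EB_{x^*(i)x^*(j)}$. We call this common mean $P_{ij}$.
- **(M2)** The covariances $c_{ij}:=\operatorname{Cov}(A_{ij},B_{x^*(i)x^*(j)})$ are nonnegative, and $\sum_jc_{ij}\ge\rho n$ for every $i$.

Nothing is assumed about $P$. It may have any rank, repeated rows or a large automorphism group. Most of the edges may be deterministic.

**CGW model.** Here the pairs are i.i.d. centered Gaussian vectors with correlation $\sqrt{1-\sigma^2}$. Keeping only the signs gives an instance of the model above with constant $P$.

### 1.4 Related work

**Information-theoretic limits.** The recovery thresholds for the CGW model and for dense Erdős–Rényi graphs were determined in [6]. For inhomogeneous graphs, Rácz and Sridhar [7] give sufficient conditions through an estimator that is not known to be efficient.

**Efficient algorithms.**

- *Homogeneous models.* Degree profiles [8] and spectral methods [9] tolerate noise $1/\mathrm{polylog}(n)$. Constant noise was reached in quasi-polynomial time in [10], and in polynomial time for sparse graphs in [11]. Tree statistics succeed when the squared correlation exceeds Otter's constant $0.338\ldots$ [12, 13]. Every constant correlation is covered by [2, 3]. Low-degree bounds suggest that the exponent of the running time must grow as the correlation vanishes [14].
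- *Structured models.* Ding, Fei and Wang [4] allow unknown edge probabilities, including sparse ones, at correlation $1-O(\log^{-2}n)$. Chai and Rácz [15] treat block models with two communities above Otter's threshold. Huang, Jiao, Li and Li [16] reach every constant correlation for a random geometric model, which our assumptions do not include.
- *Worst-case and smoothed instances.* Dense instances of (P) have additive approximations in quasi-polynomial time [17]. Smoothed analyses of graph isomorphism [18, 19] concern two identical copies of the perturbed graph.

**Projected power method and sources of our method.** PPM was proposed for graph matching in [20] and analyzed for the CGW model in [1]. Two ideas below are due to Ding and Li [2]: a rapidly growing number of features can compensate for their decaying correlation, and a bounded number of seeds can be found by enumeration. Splitting the vertices into layers and leave-one-out identities are standard devices. Gaussian convolution as a route to concentration appears in [21].

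Our additions are a regression step that controls the unknown means, a Cauchy–Schwarz recursion that replaces the tracking of joint laws, and a rounding argument based on positive semidefiniteness.

## 2 Algorithm

**Parameters.** Put $\rho_0=\rho/16$, $\theta=2^{-26}\rho_0^3$ and $K_0=\lceil\theta^{-100}\rceil$. Let $T$ be the largest integer with $K_0^{2^T}\le n^{0.9}$, and set

$$K=\lfloor n^{0.9/2^T}\rfloor,\qquad m_t=K^{2^t},\qquad\alpha_t=2^{-t-1},\qquad\lambda=n^{0.11}.$$

Then

$$K_0\le K\le K_0^2,\qquad n^{0.8}\le m_T\le n^{0.9},\qquad2^T\le\log n,\qquad\theta^{2^T}\ge n^{-0.01}.\tag{1}$$

For the lower bound on $m_T$, note that $m_T\ge n^{0.9}2^{-2^T}$ and $2^{2^T}\le n^{0.9/\log_2K_0}$.

**Preprocessing.** Let $h$ be the standard normal distribution function. Independently for each entry $a$ above the diagonal of $A$ or $B$, draw $\beta\sim\mathrm{Bernoulli}(a)$ and $g\sim\mathcal N(0,1)$. Replace $a$ and its mirror entry by $h(\beta+g)$.

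**Features.** Each graph is processed separately, using the map

$$\operatorname{sq}(y)=\frac{y\otimes y}{1+\|y\|^2}.$$

> **Algorithm 1 (vertex features).** Input: a matrix $A$ and distinct vertices $s_1,\dots,s_K$.
>
> 1. Let $V_0=\{s_1,\dots,s_K\}$ and $H_0=H_T=\emptyset$. Independently, put each other vertex in at most one class: in $V_t$ with probability $\alpha_t$ for $1\le t\le T$, and in $H_t$ with probability $\alpha_{t+1}$ for $1\le t<T$.
> 2. Let $U_0=\Phi_0\in\mathbb R^{V_0\times K}$ have row $\sqrt{n/K}\,e_r$ at $s_r$.
> 3. For $t=1,\dots,T$:
>    - (power step) for $j\in V_t$, let $y_j=n^{-1/2}\sum_lA_{jl}(U_{t-1})_l$;
>    - (lifting) let $\Phi_t\in\mathbb R^{V_t\times m_t}$ have rows $\operatorname{sq}(y_j)$;
>    - (regression) let $D_t=A[H_t,V_t]/\sqrt n$, $M_t=(I+D_t^\top D_t)^{-1}$ and $U_t=M_t\Phi_t$.
> 4. Return $\Psi=\Phi_T(I+\Phi_T^\top\Phi_T/\lambda^2)^{-1}\in\mathbb R^{n\times m_T}$.

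We call the choice made in step 1 a *partition*. Note that $U_T=\Phi_T$, and that $\|U_t\|_F^2\le\|\Phi_t\|_F^2\le n$ for all $t$.

> **Algorithm 2 (seeded matching).** Input: $A$, $B$, and $K$ distinct vertices in each graph.
>
> 1. Preprocess $A$ and $B$.
> 2. Let $\hat F_A$ and $\hat F_B$ be the averages of $n$ independent runs of Algorithm 1 on $A$ and on $B$.
> 3. Let $\hat X=(\hat F_A\hat F_B^\top)^{\circ2}/n$ and $X^{(0)}=\tilde\tau(A\hat XB)$.
> 4. Return $\tau(AX^{(0)}B)$.

**Remark 1 (relation with PPM).** Let $U,U'$ be the features of the two graphs at some level, and let $X=UU'^\top$. The inner product of the next lifted features of $i$ and $k$ is $(AXB)_{ik}^2$, up to normalization. So Algorithm 1 runs PPM in factored form, with the projection replaced by entrywise squaring.

**Remark 2 (regression).** Without the regression step, a large singular value of $P$ could multiply the features by a factor of order $\sqrt n$ in one power step. The vertices in $H_t$ are a sample of those that will use $\Phi_t$ next. The matrix $M_t$ damps the directions that they amplify.

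## 3 Main results

### 3.1 Exact recovery from a bounded number of seeds

Call a $K$-tuple $\mathbf s$ of distinct vertices *representative* if $\frac1K\sum_rc_{js_r}\ge\rho/2$ for all but at most $2^{-11}\rho n$ vertices $j$. If $c_{ij}\ge\rho$ for all $i\ne j$, every tuple is representative.

In general, a uniformly random tuple fails the inequality at a given $j$ with probability at most $e^{-K\rho^2/2}$, by Hoeffding's inequality. By Markov's inequality it is representative with probability at least $0.99$.

**Theorem 1.** *Let $(A,B)\sim\mathcal M(n,\rho,x^*)$ and let $\mathbf s$ be a fixed representative tuple. Run Algorithm 2 with the seeds $\mathbf s$ and $x^*(\mathbf s)$. With probability $1-o(1)$, the initial point $X^{(0)}$ agrees with $x^*$ on all but $n^{0.8}$ vertices, and the output equals $x^*$. The running time is $O(n^4\log\log n)$.*

### 3.2 Exact recovery without seeds

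**Theorem 2.** *Let $(A,B)\sim\mathcal M(n,\rho,x^*)$. Run Algorithm 2 for every pair of $K$-tuples, and return the candidate with the largest objective in* (P). *The result equals $x^*$ with probability $1-o(1)$, uniformly over the model. The running time is $O(n^{2K+5})$, where $K\le(2/\rho)^C$.*

**Corollary 1.** *Fix $\varepsilon\in(0,1/2)$. In each of the following models, an arbitrary relabeling of the second graph can be recovered exactly, with probability $1-o(1)$, in time $n^{\mathrm{poly}(1/\varepsilon)}$. The algorithm needs only $\varepsilon$.*

1. *Start from any graph $G_0$ on $[n]$ and flip each vertex pair independently with probability $\varepsilon$, obtaining $G$. We observe two copies of $G$, in each of which every pair is flipped independently with probability $1/2-\varepsilon$.*
2. *A mother graph has independent edges with arbitrary probabilities $p_{ij}\in[\varepsilon,1-\varepsilon]$. Each observed graph keeps each of its edges independently with probability $s\ge\varepsilon$.*
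3. *We observe $M+A'$ and $M+B'$. Here $M$ is any symmetric matrix with $|M_{ij}|\le1$, and $(A',B')$ is a CGW pair with unit variances and $\sqrt{1-\sigma^2}\ge\varepsilon$.*

By conditioning on latent variables, part 2 covers all block, graphon and latent position models whose connection probabilities lie in $[\varepsilon,1-\varepsilon]$.

**Remark 3 (the assumptions).** Some relation between the means is necessary. Let $G_{ij},Q_{ij}$ be independent fair bits. Given these, let $A_{ij}$ and $B_{x^*(i)x^*(j)}$ be independent bits with means $(G_{ij}+Q_{ij})/2$ and $(G_{ij}+1-Q_{ij})/2$. For each fixed $Q$, all covariances equal $1/16$. For random $Q$, however, the two graphs are independent, so no estimator works for all $Q$.

Some condition at every vertex is also necessary. Two vertices with identical deterministic rows cannot be told apart.

## 4 Proofs

### 4.1 Proof of Theorem 1

The law of the output of Algorithm 1 is equivariant under relabeling, so we assume $x^*=\mathrm{id}$. The first lemma, proved in Appendix A, describes the effect of preprocessing.

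**Lemma 1.** *The preprocessed pair has the following properties.*

1. *It satisfies* (M1) *and* (M2)*, with all covariances multiplied by one constant in $[1/16,1]$.*
2. *On an extended probability space there is a random matrix $W$ given which $A$ and $B$ are i.i.d.*
3. *For smooth functions $f$ of the entries above the diagonal, $\operatorname{Var}f\le2\,\mathbb E\|\nabla f\|^2$. If $f$ is $L$-Lipschitz, then $\mathbb P(|f-\mathbb Ef|\ge u)\le2e^{-u^2/(4L^2)}$. Both bounds hold conditionally on any set of pairs $(A_{ij},B_{ij})$.*

In this subsection $A,B,P,c_{ij}$ refer to the preprocessed pair. Thus $\sum_jc_{ij}\ge\rho_0n$ for all $i$, and $\frac1K\sum_rc_{js_r}\ge\rho_0/2$ for all but $\rho_0n/128$ vertices $j$. Part 2 implies, for every vector-valued $f$,

$$\mathbb E\langle f(A),f(B)\rangle=\mathbb E\big\|\mathbb E[f(A)\mid W]\big\|^2\ge0.\tag{2}$$

Let $F(A)$ be the expectation of $\Psi$ over the partition, and put $S=F(A)F(B)^\top$.

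#### Step 1. The features retain the correlation

**Proposition 1.** *For every vertex $i$, we have $\frac1n\sum_jc_{ij}\,\mathbb ES_{jj}\ge n^{-0.02}/4$.*

We compare the features of $A$ with *test features* built from the centered matrix $\xi=B-P$. These are used only in the analysis.

Draw a second, independent partition with layers $V'_t$. Let $Y_0=\Phi_0$. For $t\ge1$ and $j\in V'_t$, define

$$\tilde y_j=\frac1{\sqrt n}\sum_l\xi_{jl}(Y_{t-1})_l,\qquad Z_j=\frac1{2n}\sum_{l\ne l'}\xi_{jl}\xi_{jl'}\,(Y_{t-1})_l\otimes(Y_{t-1})_{l'}.$$

Let $Y_t$ be the matrix with rows $Z_j$ if that matrix satisfies

$$\|Y_t\|_F^2\le n,\qquad\|Y_t\|^2\le n/m_t,\tag{3}$$

and let $Y_t=0$ otherwise. So (3) always holds, including for $t=0$. The next lemma is proved in Appendix A.

**Lemma 2.** *Fix the second partition. Then $\mathbb E\|Z_j\|^4\le C$ for every $j$. For each $t$, the matrix with rows $Z_j$, $j\in V'_t$, violates* (3) *with probability at most $n^{-10}$.*

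For fixed partitions, define

$$b_t(i)=\frac1n\sum_jc_{ij}\,\mathbb E\langle(U_t)_j,(Y_t)_j\rangle\quad(i\in[n]),\qquad w_j=\mathbb E\|y_j\|^2\quad(j\in V_t,\ t\ge1).$$

In particular $b_0(i)=\frac1K\sum_rc_{is_r}$. The following lemma shows that the regression step keeps $w_j$ bounded on average, whatever $P$ is.

**Lemma 3.** *For each $t\ge1$, the expectation of $\sum_{j\in V_t}w_j$ over the first partition is at most $n$.*

*Proof.* For $t=1$ we have $\|y_j\|\le1$. Let $t\ge2$ and fix $A$. Write $D,M,\Phi$ for $D_{t-1},M_{t-1},\Phi_{t-1}$.

Fix a vertex $j$ that is not a seed, and fix the classes of all other vertices. We compare the events $j\in V_t$ and $j\in H_{t-1}$, which are equally likely. The matrix $\Phi$ is the same on both. Let $M^{(-j)}$ be $M$ computed from $H_{t-1}\setminus\{j\}$. Put $a=A[\{j\},V_{t-1}]/\sqrt n$ and $z=aM^{(-j)}\Phi$.

If $j\in V_t$, then $y_j=z$. If $j\in H_{t-1}$, the Sherman–Morrison formula gives

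$$(DM\Phi)_j=\frac{z}{1+aM^{(-j)}a^\top},$$

and the denominator is at most $2$ because $\|a\|\le1$. Summing over $j$,

$$\mathbb E\sum_{j\in V_t}\|y_j\|^2\le4\,\mathbb E\|DM\Phi\|_F^2\le n,$$

since $\|DM\|\le1/2$ and $\|\Phi\|_F^2\le n$. ∎

The next lemma is the main step. Its right-hand side involves squares, so it holds whatever the signs of the earlier quantities.

**Lemma 4.** *For all partitions, all $1\le t\le T$ and all $i$,*

$$b_t(i)\ge\frac1{4n}\sum_{j\in V_t\cap V'_t}c_{ij}\frac{b_{t-1}(j)^2}{1+w_j}-\frac1{m_{t-1}}-Cn^{-1/4}.$$

*Proof.* Only vertices $j\in V_t\cap V_t'$ contribute to $b_t(i)$. By Lemma 2 and Cauchy–Schwarz, replacing each $(Y_t)_j$ by $Z_j$ changes $b_t(i)$ by $O(n^{-5})$.

Fix such a vertex $j$. Let $\mathcal F_j$ be generated by the pairs $(A_e,B_e)$ with $j\notin e$. The matrices $U_{t-1}$ and $Y_{t-1}$ are $\mathcal F_j$-measurable, and so are the rows of $\Phi_t$ other than $j$. Since $\mathbb E[A_{jl}\xi_{jl'}]=c_{jl}\mathbf 1_{l=l'}$, we get

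$$\mathbb E\langle y_j,\tilde y_j\rangle=b_{t-1}(j).\tag{4}$$

Let $d$ be column $j$ of $D_t$. Let $D_-$ consist of the other columns, and $\Phi_-$ of the other rows of $\Phi_t$. Block inversion of $I+D_t^\top D_t$ gives

$$(U_t)_j=\mu\big(\operatorname{sq}(y_j)-\mathcal V^\top d\big),\qquad\mu=\frac1{1+d^\top Nd},$$

where $N=(I+D_-D_-^\top)^{-1}$ and $\mathcal V=ND_-\Phi_-$ are $\mathcal F_j$-measurable. Since $\|d\|\le1$, we have $\mu\in[1/2,1]$. If $H_t$ is empty, then $\mu=1$ and the second term is absent.

*The main term.* By the definition of $Z_j$ and by (3),

$$\langle\operatorname{sq}(y_j),Z_j\rangle=\frac{\langle y_j,\tilde y_j\rangle^2-\frac1n\sum_l\xi_{jl}^2\langle y_j,(Y_{t-1})_l\rangle^2}{2(1+\|y_j\|^2)}\ge\frac{\langle y_j,\tilde y_j\rangle^2}{2(1+\|y_j\|^2)}-\frac1{2m_{t-1}}.$$

Cauchy–Schwarz and (4) now give

$$\mathbb E\big[\mu\langle\operatorname{sq}(y_j),Z_j\rangle\big]\ge\frac{b_{t-1}(j)^2}{4(1+w_j)}-\frac1{2m_{t-1}}.$$

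*The regression term.* Given $\mathcal F_j$, the vector $\mathcal V^\top d$ is linear in the edges at $j$. Each term of $Z_j$ contains centered factors from two distinct edges at $j$. Hence $\mathbb E[\langle\mathcal V^\top d,Z_j\rangle\mid\mathcal F_j]=0$, and in $\mathbb E[\mu\langle\mathcal V^\top d,Z_j\rangle]$ we may replace $\mu$ by $\mu-\bar\mu$, where $\bar\mu=\mathbb E[\mu\mid\mathcal F_j]$.

Resampling coordinate $l$ of $d$ changes $\mu$ by at most $2|(Nd)_l|/\sqrt n+1/n$. The Efron–Stein inequality therefore gives $\mathbb E(\mu-\bar\mu)^4\le\mathbb E(\mu-\bar\mu)^2\le5/n$. Also $\|\mathcal V^\top d\|\le1+2\|(U_t)_j\|$. Hölder's inequality with exponents $4,2,4$ and Lemma 2 yield

$$\big|\mathbb E[\mu\langle\mathcal V^\top d,Z_j\rangle]\big|\le Cn^{-1/4}\big(1+\mathbb E\|(U_t)_j\|^2\big).$$

Multiply both estimates by $c_{ij}/n\le1/n$, sum over $j$, and use $\|U_t\|_F^2\le n$. ∎

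*Proof of Proposition 1.* Call the pair of partitions *good* if, for all $1\le t\le T$ and all $i$,

$$\sum_{j\in V_t\cap V_t'}c_{ij}\ge\frac{\rho_0\alpha_t^2n}2\qquad\text{and}\qquad\sum_{j\in V_t}w_j\le2^{t+2}n.$$

The first family of conditions holds with probability $1-o(1)$ by Hoeffding's inequality, since $\alpha_t\ge1/(2\log n)$. The second holds with probability at least $3/4$ by Lemma 3 and Markov's inequality. So the pair is good with probability at least $1/2$.

Let $\eta_t=\rho_0^{-2}2^{5t+25}\theta^{2^t}$, so that $\eta_0=\rho_0/2$. By (1), the two error terms in Lemma 4 sum to at most $2\theta^{2^t}\le\eta_t$. We claim that, for a good pair, $b_t(i)\ge\eta_t$ for all $i$ and all $t\ge1$.

We argue by induction on $t$. Put $L_t=2^{3t+7}/\rho_0$. At most $\rho_0\alpha_t^2n/8$ vertices of $V_t$ have $w_j>L_t$. At most $\rho_0\alpha_t^2n/8$ vertices have $b_{t-1}(j)<\eta_{t-1}$: for $t=1$ this holds because the seeds are representative, and for $t\ge2$ there are none. The remaining vertices of $V_t\cap V_t'$ have total weight $\sum c_{ij}\ge\rho_0\alpha_t^2n/4$. Lemma 4 gives

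$$b_t(i)\ge\frac{\rho_0\alpha_t^2}{32L_t}\,\eta_{t-1}^2-\eta_t=2\eta_t-\eta_t=\eta_t,$$

which proves the claim.

For any pair of partitions, good or not, Lemma 4 gives $b_T(i)\ge-2\theta^{2^T}$. So the average of $b_T(i)$ over the partitions is at least

$$\eta_T/2-2\theta^{2^T}\ge\theta^{2^T}\ge n^{-0.01}.$$

We now pass from $\Phi_T$ to $\Psi$. Step 4 of Algorithm 1 lowers a singular value $u$ by $u^3/(\lambda^2+u^2)\le u^2/(2\lambda)$. Hence $\Phi_T-\Psi$ has nuclear norm at most $n/(2\lambda)$. By (1) and (3), $\|Y_T\|\le n^{0.1}$. So replacing $\Phi_T$ by $\Psi$ changes $b_T(i)$ by at most $n^{0.1}/(2\lambda)=n^{-0.01}/2$. Averaging over the first partition,

$$\frac1n\sum_jc_{ij}\,\mathbb E\langle F(A)_j,(Y_T)_j\rangle\ge\frac{n^{-0.01}}2.$$

The matrix $Y_T$ is a function of $B$ and the second partition. So $F(A)$ may be replaced here by $\bar F=\mathbb E[F(A)\mid W]$. By Cauchy–Schwarz and $\|Y_T\|_F^2\le n$,

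$$\frac1n\sum_jc_{ij}\,\mathbb E\|\bar F_j\|^2\ge n^{-0.02}/4.$$

Finally, $\mathbb E\|\bar F_j\|^2=\mathbb ES_{jj}$ by (2). ∎

#### Step 2. The features are stable

The following deterministic lemma is proved in Appendix B.

**Lemma 5.** *For each symmetric $A$ with entries in $[0,1]$ there is a matrix $\Theta\succeq0$, with $\operatorname{tr}\Theta\le n^{o(1)}$, such that the derivative of $F$ at $A$ in any symmetric direction $E$ satisfies*

$$\|\mathrm dF[E]\|_F^2\le\operatorname{tr}(E\Theta E).$$

One consequence is that $F$ is $n^{o(1)}$-Lipschitz in Frobenius norm.

For a second consequence, let $(A^{(i)},B^{(i)})$ be obtained by resampling all the pairs at vertex $i$. Lemma 5 gives $\|\partial_{ij}F\|_F^2\le\Theta_{ii}+\Theta_{jj}$. By the conditional variance bound in Lemma 1,

$$\sum_i\mathbb E\|F(A)-F(A^{(i)})\|_F^2\le4\sum_{i\ne j}\mathbb E\|\partial_{ij}F\|_F^2\le n^{1+o(1)}.\tag{5}$$

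Let $\mathcal K$ be the convex set of $n\times m_T$ matrices with operator norm at most $\lambda/2$ and all row norms at most $1$. It contains $\Psi$, and hence $F(A),F(B),\hat F_A,\hat F_B$. For $G,G'\in\mathcal K$ put $X(G,G')=(GG'^\top)^{\circ2}/n$. Its entries are nonnegative, and

$$\text{every row and column of }X(G,G')\text{ sums to at most }\lambda^2/n=n^{-0.78}.\tag{6}$$

Moreover $\|GG'^\top\|_F\le\lambda\sqrt n/2$. Factoring the difference of squares and using Cauchy–Schwarz,

$$\|X(G_1,G_1')-X(G_2,G_2')\|_1\le n^{-0.28}\big(\|G_1-G_2\|_F+\|G_1'-G_2'\|_F\big).\tag{7}$$

#### Step 3. The initial point is almost exact

Let $X=X(F(A),F(B))$, $R=AXB$ and $\bar R=\mathbb ER$. By (6), (7) and Lemma 5, each $R_{ik}$ is an $n^{-0.28+o(1)}$-Lipschitz function of $(A,B)$. Lemma 1 and a union bound give $\max_{i,k}|R_{ik}-\bar R_{ik}|\le n^{-0.25}$ with probability $1-o(1)$.

The averages in Algorithm 2 satisfy $\mathbb E\|\hat F_A-F(A)\|_F^2\le1$, and likewise for $B$. By Markov's inequality and (7), with probability $1-o(1)$,

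$$\max_{i,k}\big|(A\hat XB)_{ik}-\bar R_{ik}\big|\le2n^{-0.25}.\tag{8}$$

We have $R_{ik}=\langle r_i(A),r_k(B)\rangle$, where $r_i(A)=n^{-1/2}\sum_jA_{ij}F(A)_j^{\otimes2}$. Since $A$ and $B$ are conditionally i.i.d., $\bar R$ is symmetric and positive semidefinite. In particular

$$\Delta_{ik}:=\bar R_{ii}+\bar R_{kk}-2\bar R_{ik}\ge0.$$

**Lemma 6.** *All but $n^{0.53}$ vertices $i$ satisfy $\Delta_{ik}\ge n^{-0.04}/32$ for every $k\ne i$.*

*Proof.* Write

$$\Delta_{ik}=\mathbb E\sum_{j,l}(A_{ij}-A_{kj})\,X_{jl}\,(B_{il}-B_{kl}).$$

Replace $X$ and the rows $A_k,B_k$ by their versions $X^{(i)},A^{(i)}_k,B^{(i)}_k$ computed from $(A^{(i)},B^{(i)})$. Only entry $i$ of these two rows changes. By (6), the error is at most $\iota_i+2n^{-0.78}$, where $\iota_i=\mathbb E\|X-X^{(i)}\|_1$.

The pair $(A^{(i)},B^{(i)})$ has the law of $(A,B)$ and is independent of the original edges at $i$. Integrating over those edges, the new expression equals

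$$\sum_jc_{ij}\,\mathbb EX_{jj}+\mathbb E\sum_{j,l}(P_{ij}-A_{kj})\,X_{jl}\,(P_{il}-B_{kl}).$$

The second term has the form (2), so it is nonnegative. The first equals $\frac1n\sum_jc_{ij}\mathbb ES_{jj}^2$. By Jensen's inequality and Proposition 1, it is at least $n^{-0.04}/16$.

By (5) and (7), $\sum_i\iota_i^2\le n^{0.44+o(1)}$. So at most $n^{0.52+o(1)}$ vertices have $\iota_i>n^{-0.04}/40$. All the others satisfy the claim. ∎

The permutation $x^{(0)}$ maximizes $\sum_i(A\hat XB)_{i,x(i)}$. Comparing it with the identity and using (8),

$$\frac12\sum_i\Delta_{i,x^{(0)}(i)}=\sum_i\big(\bar R_{ii}-\bar R_{i,x^{(0)}(i)}\big)\le4n^{0.75}.$$

By Lemma 6, $x^{(0)}$ moves at most $256n^{0.79}+n^{0.53}\le n^{0.8}$ vertices.

#### Step 4. One iteration of PPM is exact

Let $Q=AX^{(0)}B$. Each entry of $Q$ is within $n^{0.8}$ of the same entry of $AB$. By Hoeffding's inequality, with probability $1-o(1)$ and for all $i,k$,

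$$(AB)_{ik}=\langle P_i,P_k\rangle+\mathbf 1_{i=k}\sum_jc_{ij}+O(\sqrt{n\log n}).$$

Hence, for all $i\ne k$,

$$Q_{ii}+Q_{kk}-2Q_{ik}\ge\|P_i-P_k\|^2+2\rho_0n-O(n^{0.8})>0.$$

So the largest entry of every principal submatrix of $Q$ lies on the diagonal. The greedy rule therefore selects a diagonal entry at each step, and $\tau(Q)=\mathrm{Id}$.

**Conclusion.** Since $m_t\le n$, each run of Algorithm 1 costs $O(Tn^3)$, with $T=O(\log\log n)$. There are $2n$ runs, and the remaining steps cost $O(n^3)$. This proves Theorem 1. ∎

### 4.2 Proof of Theorem 2

A representative tuple exists by the discussion in Section 3.1. By Theorem 1, $x^*$ is among the candidates with probability $1-o(1)$. It remains to show that $x^*$ is the unique maximizer of (P) for the original matrices.

Take $x^*=\mathrm{id}$ and let $f$ be the objective. Suppose that $x$ moves $k\ge2$ vertices. At each moved vertex, at most one incident pair $e$ satisfies $x(e)=e$. Hence

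$$\mathbb E[f(\mathrm{id})-f(x)]=\frac12\sum_e(P_e-P_{x(e)})^2+\sum_{e:\,x(e)\ne e}c_e\ge\frac k2(\rho n-1).$$

The difference $f(\mathrm{id})-f(x)$ depends on at most $kn$ independent pairs, each of which changes it by at most $3$. By McDiarmid's inequality, it is nonpositive with probability $e^{-\Omega(\rho^2kn)}$. At most $n^k$ permutations move $k$ vertices, and a union bound completes the proof. ∎

### 4.3 Proof of Corollary 1

In parts 1 and 2, (M1) is clear. The covariances are $4\varepsilon^3(1-\varepsilon)$ and $s^2p_{ij}(1-p_{ij})$, respectively.

In part 3, replace each off-diagonal entry by the indicator that it is positive. The two indicators have equal means. Their Hermite expansion shows that their covariance is at least $\sqrt{1-\sigma^2}\,h'(M_{ij})^2\ge\varepsilon h'(1)^2$.

In all three cases Theorem 2 applies with $\rho=\Omega(\varepsilon^3)$. ∎

## 5 Concluding remarks

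For dense graphs with independent edges, constant correlation suffices for exact matching in polynomial time, regardless of the structure in the means. The same construction supplies the initialization for PPM sought in [1], without a model for the graphs.

The number of seeds in our proof is a very large polynomial in $1/\rho$. We have not optimized it, and we make no claim about practical performance.

Our theorems do not cover sparse graphs, where the concentration used in Steps 2 and 3 is not available. It is natural to expect the result for all polynomial average degrees, as in the homogeneous case [3]. We also do not know whether independence of the edges can be replaced by a lower bound of order $n^2$ on the entropy of the mother graph, at least for partial recovery.

## References

1. E. Araya, G. Braun, H. Tyagi. Seeded graph matching for the correlated Gaussian Wigner model via the projected power method. arXiv:2204.04099.
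2. J. Ding, Z. Li. A polynomial time iterative algorithm for matching Gaussian matrices with non-vanishing correlation. arXiv:2212.13677.
3. J. Ding, Z. Li. A polynomial-time iterative algorithm for random graph matching with non-vanishing correlation. arXiv:2306.00266.
4. J. Ding, Y. Fei, Y. Wang. Efficiently matching random inhomogeneous graphs via degree profiles. *Ann. Statist.*, 2025.
5. J. Lubars, R. Srikant. Correcting the output of approximate graph matching algorithms. *INFOCOM*, 2018.
6. Y. Wu, J. Xu, S. H. Yu. Settling the sharp reconstruction thresholds of random graph matching. *IEEE Trans. Inform. Theory*, 2022.
7. M. Z. Rácz, A. Sridhar. Matching correlated inhomogeneous random graphs using the $k$-core estimator. *ISIT*, 2023.
8. J. Ding, Z. Ma, Y. Wu, J. Xu. Efficient random graph matching via degree profiles. *Probab. Theory Related Fields*, 2021.
9. Z. Fan, C. Mao, Y. Wu, J. Xu. Spectral graph matching and regularized quadratic relaxations I, II. *Found. Comput. Math.*, 2023.
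10. B. Barak, C.-N. Chou, Z. Lei, T. Schramm, Y. Sheng. (Nearly) efficient algorithms for the graph matching problem on correlated random graphs. *NeurIPS*, 2019.
11. C. Mao, M. Rudelson, K. Tikhomirov. Exact matching of random graphs with constant correlation. *Probab. Theory Related Fields*, 2023.
12. C. Mao, Y. Wu, J. Xu, S. H. Yu. Random graph matching at Otter's threshold via counting chandeliers. arXiv:2209.12313.
13. J. Cheng, Z. Wang, L. Ying. Near-quadratic error-free graph matching above Otter's threshold via approximate local tree correlation testing. arXiv:2611.02281.
14. J. Ding, H. Du, Z. Li. Low-degree hardness of detection for correlated Erdős–Rényi graphs. arXiv:2311.15931.
15. S. Chai, M. Z. Rácz. Efficient graph matching for correlated stochastic block models. arXiv:2412.02661.
16. D. Huang, A. Jiao, S. Li, Z. Li. Graph matching in random geometric graphs I: Efficient algorithms. arXiv:2610.16675.
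17. S. Arora, A. Frieze, H. Kaplan. A new rounding procedure for the assignment problem with applications to dense graph arrangement problems. *Math. Program.*, 2002.
18. J. Gaudio, M. Z. Rácz, A. Sridhar. Average-case and smoothed analysis of graph isomorphism. *Ann. Appl. Probab.*, 2025.
19. M. Anastos, M. Kwan, B. Moore. Smoothed analysis for graph isomorphism. *STOC*, 2025.
20. E. Onaran, S. Villar. Projected power iteration for network alignment. *Wavelets and Sparsity XVII*, 2017.
21. D. Zimmermann. Logarithmic Sobolev inequalities for mollified compactly supported measures. *J. Funct. Anal.*, 2013.
22. S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.
23. J. A. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.*, 2012.
24. D. Bakry, I. Gentil, M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators*. Springer, 2014.

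## Appendix A. Proofs of Lemmas 1 and 2

*Proof of Lemma 1.* For a fixed pair of vertices, let $\beta,\beta'$ be the two bits drawn in preprocessing. They have the original common mean $p$ and the original covariance $c$. Moreover $\mathbb E[h(\beta+g)\mid\beta]=h(\beta/\sqrt2)$. This is affine in $\beta$, with slope $h(1/\sqrt2)-1/2\in(1/4,1)$. Part 1 follows.

We have $0\le c\le p(1-p)$. With probability $c/(p(1-p))$ let $W_{ij}$ be a Bernoulli$(p)$ variable, and otherwise let $W_{ij}=p$. If $p\in\{0,1\}$, simply take $W_{ij}=p$. Two conditionally independent Bernoulli$(W_{ij})$ bits then have mean $p$ and covariance $c$, so they have the law of $(\beta,\beta')$. This proves part 2.

The vector $(\beta+g,\beta'+g')$ has a density $e^{-V}$ with

$$\nabla^2V(z)=I-\operatorname{Cov}\big((\beta,\beta')\mid z\big)\succeq I/2,$$

because the covariance matrix of two bits has trace at most $1/2$. The same Hessian bound holds for any product of such laws. Since $h$ is $1$-Lipschitz, part 3 follows from the Bakry–Émery criterion in Appendix C. ∎

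*Proof of Lemma 2.* Condition on $Y_{t-1}$. The edges from $V'_t$ to $V'_{t-1}$ have not been used so far, so the rows $Z_j$ are independent. Write $Y=Y_{t-1}$ and $\Sigma=Y^\top Y/n$. By (3), $\operatorname{tr}\Sigma\le1$ and $\|\Sigma\|\le1/m_{t-1}$.

We have $\mathbb E\|\tilde y_j\|^2\le1$, and resampling $\xi_{jl}$ changes $\|\tilde y_j\|$ by at most $\|Y_l\|/\sqrt n$. McDiarmid's inequality gives $\mathbb P(\|\tilde y_j\|\ge1+u)\le e^{-2u^2}$. Since $\|Z_j\|\le(\|\tilde y_j\|^2+1)/2$, the fourth moment bound follows. It also follows that $\max_j\|Z_j\|\le\log^2n$, except with probability $e^{-\Omega(\log^2n)}$.

The products $\xi_{jl}\xi_{jl'}$, $l<l'$, are orthogonal, with second moments at most $1$. So for any vector $v$,

$$\mathbb E\langle v,Z_j\rangle^2\le\frac1{2n^2}\sum_{l,l'}\langle v,Y_l\otimes Y_{l'}\rangle^2=\frac12\langle v,(\Sigma\otimes\Sigma)v\rangle.$$

Thus $\mathbb EZ_jZ_j^\top$ has trace at most $1/2$ and norm at most $1/(2m_t)$. The same bounds hold for the truncated rows $Z_j\mathbf 1_{\|Z_j\|\le\log^2n}$.

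For the truncated rows, Hoeffding's inequality gives the first bound in (3), except with probability $e^{-\Omega(n/\log^8n)}$. The matrix Bernstein inequality gives the second, except with probability $2m_te^{-\Omega(n/(m_t\log^4n))}$. Both are negligible because $m_t\le n^{0.9}$. ∎

## Appendix B. Proof of Lemma 5

Fix $A$. For a given partition, let $G_t=A[V_{t+1},V_t]/\sqrt n$. Say that $\Gamma\ge1$ is *admissible* if

$$G_t^\top G_t\preceq\Gamma\,(I+D_t^\top D_t)\qquad\text{for all }1\le t<T.$$

The value $\Gamma=n$ is always admissible, because $\|G_t\|_F^2\le n$.

**A small value is usually admissible.** Take $\Gamma=\log^4n$. Let $a_l=A_l/\sqrt n$ for the vertices $l$ that are not seeds, so that $\|a_l\|\le1$. Put

$$\Sigma=\sum_la_la_l^\top,\qquad\Sigma_H=\sum_{l\in H_t}a_la_l^\top,\qquad\Lambda=\Sigma+\Gamma I,\qquad\alpha=\alpha_{t+1}.$$

The matrices $(\mathbf 1_{l\in H_t}-\alpha)\Lambda^{-1/2}a_la_l^\top\Lambda^{-1/2}$ are independent and centered. They have norm at most $1/\Gamma$, and their total variance is at most $\alpha/\Gamma$. By the matrix Bernstein inequality, $\Sigma_H\succeq\alpha\Sigma-\alpha\Lambda/2$, except with probability $2ne^{-\alpha\Gamma/10}$. On this event

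$$\Sigma\preceq\tfrac2\alpha\Sigma_H+\Gamma I\preceq\Gamma(I+\Sigma_H).$$

Now restrict to the principal submatrix indexed by $V_t$. There $\Sigma_H$ becomes $D_t^\top D_t$, and $\Sigma$ dominates $G_t^\top G_t$. So $\log^4n$ is admissible except with probability $e^{-\Omega(\log^3n)}$.

**The derivative for a fixed partition.** Let $\Gamma$ be admissible and $1\le t<T$, and drop the index $t$. Then $\|GM^{1/2}\|\le\sqrt\Gamma$. Since $\|M^{1/2}\|\le1$ and $\|M^{1/2}D^\top\|\le1$, both $\|GM\|$ and $\|GMD^\top\|$ are at most $\sqrt\Gamma$. The vectors $y_j$, $j\in V_{t+1}$, are the rows of $GM\Phi$, and

$$\mathrm d(GM\Phi)=\mathrm dG\,U+GM\,\mathrm d\Phi-GM\,\mathrm dD^\top DU-GMD^\top\mathrm dD\,U.$$

Here $\mathrm dG$ and $\mathrm dD$ are submatrices of $E/\sqrt n$.

At a point of norm $r$, the derivative of $\operatorname{sq}$ has norm at most $2r/(1+r^2)+2r^3/(1+r^2)^2\le2$. Therefore

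$$\|\mathrm d\Phi_{t+1}\|_F\le2\sqrt\Gamma\Big(\|\mathrm d\Phi_t\|_F+\frac{2\|EU_t\|_F+\|E(D_tU_t)\|_F}{\sqrt n}\Big),$$

where $U_t$ and $D_tU_t$ are padded to $n$ rows. This also holds for $t=0$, where $\mathrm d\Phi_0=0$ and only the term $\mathrm dG\,U$ is present.

For the last step, write $\Phi=\Phi_T$ and $N=(I+\Phi^\top\Phi/\lambda^2)^{-1}$. Then

$$\mathrm d\Psi=\mathrm d\Phi\,N-\lambda^{-2}\Phi N(\mathrm d\Phi^\top\Phi+\Phi^\top\mathrm d\Phi)N.$$

Since $\|\Phi N\|\le\lambda/2$ and $\|\Phi N\Phi^\top\|\le\lambda^2$, we get $\|\mathrm d\Psi\|_F\le3\|\mathrm d\Phi\|_F$.

Iterating and using Cauchy–Schwarz, $\|\mathrm d\Psi\|_F^2\le\operatorname{tr}(E\Theta'E)$ with

$$\Theta'=\frac{CT(4\Gamma)^T}n\sum_{t<T}\big(U_tU_t^\top+(D_tU_t)(D_tU_t)^\top\big).$$

As $\|U_t\|_F^2\le n$ and $\|D_tU_t\|_F^2\le n$, we have $\operatorname{tr}\Theta'\le CT^2(4\Gamma)^T$.

**Averaging.** Use $\Gamma=\log^4n$ when it is admissible and $\Gamma=n$ otherwise. Let $\Theta$ be the average of $\Theta'$ over the partition. Jensen's inequality gives the required bound on $\mathrm dF[E]$. Since $T=O(\log\log n)$,

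$$\operatorname{tr}\Theta\le CT^2\Big((4\log^4n)^T+(4n)^Te^{-\Omega(\log^3n)}\Big)=n^{o(1)}.\qquad∎$$

## Appendix C. Concentration inequalities

- **McDiarmid and Hoeffding** [22]. Let $f$ be a function of independent variables, and suppose that changing the $l$-th variable changes $f$ by at most $d_l$. Then $\mathbb P(f-\mathbb Ef\ge u)\le\exp(-2u^2/\sum_ld_l^2)$. For sums, the same bound holds under sampling without replacement.
- **Efron–Stein** [22]. If $f^{(l)}$ is obtained by resampling the $l$-th variable, then $\operatorname{Var}f\le\frac12\sum_l\mathbb E(f-f^{(l)})^2$.
- **Matrix Bernstein** [23]. Let $J_l$ be independent centered symmetric $m\times m$ matrices with $\|J_l\|\le L$ and $\|\sum_l\mathbb EJ_l^2\|\le v$. Then $\mathbb P(\|\sum_lJ_l\|\ge u)\le2m\exp\big(-u^2/(2v+2Lu/3)\big)$.
- **Bakry–Émery** [24]. Under a probability density $e^{-V}$ with $\nabla^2V\succeq\kappa I$, smooth functions satisfy $\operatorname{Var}f\le\kappa^{-1}\mathbb E\|\nabla f\|^2$. Moreover, $L$-Lipschitz functions satisfy $\mathbb P(|f-\mathbb Ef|\ge u)\le2e^{-\kappa u^2/(2L^2)}$.
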